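# A complexity dichotomy for graph covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed graph $H$, deciding whether an input graph covers $H$ is in P or NP-complete. The target may have loops, parallel edges, semi-edges, colours and directed edges. A dichotomy also holds for simple inputs, and both dividing lines are decidable. The Strong Dichotomy Conjecture asserts that the two lines coincide. We prove it for all targets without semi-edges and for all uncoloured regular targets, and we show that it fails for a ten-vertex target unless P = NP. We also prove that if $A$ has no semi-edges and every simple cover of $A$ covers $B$, then $A$ covers $B$.

## 1. Introduction

For a connected graph $H$, the problem $H$-Cover asks whether an input graph covers $H$. Abello, Fellows and Stillwell [1] asked in 1991 for a classification of its complexity.

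We call a graph *ordinary* if it has no semi-edges, and *simple* if it also has no loops or parallel edges. The one-vertex graph with $s$ semi-edges and $c$ loops is denoted by $F(s,c)$.

### Previous results

Bok, Fiala, Jedličková, Kratochvíl and Seifrtová [6] proved a P/NP-complete dichotomy for coloured targets with at most two vertices, extending [3, 17]. They also showed that the complexity of *surjective* and *equitable* covering of a disconnected target is governed by its components. Here "equitable" means that all vertex fibres have the same size.

The strongest other classifications known to me are the following.

- There is a dichotomy for targets whose degree partition has classes of size at most two, with hardness on simple inputs [7].
- There is a dichotomy for uncoloured ordinary targets with at most three vertices [18].
- The problem is NP-complete for simple regular targets of degree at least three [16, 11], and for trees made regular of degree at least three by adding semi-edges [4]. For a wider class of regular targets, hardness is known for the list version [5].

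The **Strong Dichotomy Conjecture** [5] states that for every $H$, the problem $H$-Cover is either in P for arbitrary inputs or NP-complete for simple inputs.

### New results

The main theorem removes all restrictions on the target.

**Theorem 1.** *Let $H$ be a connected graph.*

*(a) $H$-Cover is in P or NP-complete.*

*(b) Either $H$-Cover is in P on ordinary inputs, or, for every $g$, it is NP-complete on connected simple inputs of girth at least $g$.*

*In each part the cases are separated by a decidable criterion. For every disconnected target, the surjective and equitable covering problems are each in P or NP-complete, and so are their restrictions to simple inputs.*

The criterion is given in Theorem 6. For regular targets it becomes a short list.

**Theorem 2.** *Let $H$ be connected, uncoloured and $d$-regular, with $d\ge3$. Then $H$-Cover is in P if $H$ is $F(0,c)$, $F(1,c)$, or two vertices joined by $d$ parallel edges. Otherwise it is NP-complete on connected simple inputs of girth at least $g$, for every $g$.*

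**Theorem 3.** *The Strong Dichotomy Conjecture holds for every target without semi-edges. However, there is a connected uncoloured graph $H^*$ on ten vertices such that $H^*$-Cover is NP-complete but is in P on simple inputs. Hence the conjecture is false unless P = NP.*

The method also proves a conjecture on the relation "stronger than" stated in [6]. Kratochvíl and Nedela [15] proved special cases, including $B=F(3,0)$ and $B=F(1,1)$. See [12] for subsequent work on it.

**Theorem 4.** *Let $A$ and $B$ be connected graphs, with $A$ ordinary. If every finite simple graph that covers $A$ also covers $B$, then $A$ covers $B$.*

### Method

We show that $H$-Cover is either hard for an explicit reason or has the complexity of a finite constraint satisfaction problem (CSP). The theorem of Bulatov [8] and Zhuk [22] then applies.

The difficulty is that a CSP variable can occur many times, whereas a cover has bounded degree. We therefore need gadgets that copy values. For regular targets, [16, 5] build gadgets by splitting a vertex of a "multicover" and analyse them by counting. We keep that idea, but replace the counting by residual finiteness of modules over a free group. This works for all targets of minimum degree at least two (Lemma 8).

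## 2. Preliminaries and the criterion

A graph has vertices and *darts*. Each dart $d$ has a tail vertex and an opposite dart $\bar d$, with $\bar{\bar d}=d$. Its head is the tail of $\bar d$, and its *arc* is the pair $(\operatorname{tail}d,\operatorname{head}d)$. A dart with $\bar d=d$ is a semi-edge. The other pairs $\{d,\bar d\}$ are edges, possibly loops. Loops and pairs of parallel edges count as cycles of lengths one and two.

Vertices and darts have colours, and a directed edge is one whose two darts have different colours. We write $D(x)$ for the set of darts with tail $x$. Its size is the degree of $x$. All graphs are finite, except universal covers.

A *covering* $\varphi:G\to H$ is a colour-preserving map on vertices and darts that commutes with tails and opposites and maps each $D(x)$ bijectively onto $D(\varphi(x))$. We write $G\to H$ if a covering exists. All our covering problems are clearly in NP.

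### 2.1 Removing vertices of small degree

We recall the degree reduction of [17], extended to semi-edges in [6, 7].

*Pruning* applies to a connected graph that has a vertex of degree at least two. It deletes all vertices of degree one together with their edges. Each remaining vertex records in its colour the multiset of coloured pendant edges that it lost. Coverings preserve degrees, so $G\to H$ if and only if the pruned $G$ covers the pruned $H$.

Prune $H$ until its minimum degree is at least two or its maximum degree is at most one. If the result has maximum degree at most two, then $H$-Cover is in P. Indeed, a covering from a connected graph to such a graph is determined by the image of one dart.

Otherwise we *suppress* the vertices of degree two. For each dart $d$ at a vertex of degree at least three, follow the walk $d=d_1,\dots,d_m$ until it reaches a vertex of degree at least three. Here $d_{i+1}$ is the dart other than $\bar d_i$ at the head of $d_i$, so the walk turns around at a semi-edge. Make $\bar d_m$ the new opposite of $d$, and record the colours along the walk in the colour of $d$. Then delete the vertices of degree two. Coverings map such walks to such walks. Conversely, a covering $\varphi$ between suppressed graphs extends by $d_i\mapsto\varphi(d)_i$.

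The resulting graph $H^\circ$ has minimum degree at least three. We obtain polynomial reductions in both directions, apart from inputs that are rejected because their degrees or colours are inconsistent.

- Applying the same operations to the input reduces $H$-Cover to $H^\circ$-Cover. Ordinary inputs stay ordinary.
- Restoring the recorded paths and trees reduces $H^\circ$-Cover to $H$-Cover. This preserves connectivity, simplicity and lower bounds on girth.

It therefore suffices to classify targets of minimum degree at least three.

### 2.2 Types and obedient maps

The *blocks* of $H$ are the classes of its degree partition, which is the stable partition computed by colour refinement. The *type* of a dart $d$ is the tuple

$$(\text{block of its tail},\ \text{colour of }d,\ \text{colour of }\bar d,\ \text{block of its head}).$$

Each type $t$ has a reverse $\bar t$, and $t$ is *symmetric* if $t=\bar t$. We say that $t$ is a type *at* the block in its first coordinate. All vertices of that block have the same number $k_t\geq1$ of darts of type $t$.

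A *typed graph* has vertices labelled by blocks and darts labelled by types, subject to two conditions. Opposite darts have reverse types. A vertex labelled $A$ has exactly $k_t$ darts of each type $t$ at $A$, and no others. The labels determine the colours. We write $D_t(x)$ for the darts of type $t$ at $x$. For symmetric $t$, we write $G_t$ for the subgraph formed by the darts of type $t$.

Coverings preserve the colours computed by colour refinement. Running it on $G\sqcup H$ therefore either shows that $G\not\to H$ or makes $G$ a typed graph. Every covering from a typed graph to $H$ preserves the labels. From now on, inputs are typed and coverings preserve labels.

A block-preserving map $f:V(G)\to V(H)$ is *obedient* if, for all $x$ and $t$, the following multisets are equal:

$$\{f(\operatorname{head}d):d\in D_t(x)\}=\{\operatorname{head}\alpha:\alpha\in D_t(f(x))\}.$$

The vertex map of a covering is obedient. The next lemma is standard; compare [3].

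**Lemma 5.** *Let $H$ be connected and let $f:V(G)\to V(H)$ be obedient.*

*(i) All fibres of $f$ have the same size.*

*(ii) The map $f$ extends to a covering if and only if $G_t[f^{-1}(v)]$ covers the one-vertex graph $H_t[v]$, for every symmetric $t$ and every vertex $v$ of $H_t$.*

*(iii) An ordinary $(s+2c)$-regular graph covers $F(s,c)$ if and only if it has $s$ pairwise disjoint perfect matchings.*

*Proof.* Suppose that $H$ has $m>0$ darts of type $t$ from $u$ to $v$. The darts of type $t$ from $f^{-1}(u)$ to $f^{-1}(v)$ form an $m$-regular bipartite multigraph between disjoint copies of these fibres. This gives (i).

By König's theorem, this multigraph can be properly edge-coloured with the $m$ darts of $H$. If $(t,u,v)\ne(\bar t,v,u)$, use such a colouring for one of the two triples and the opposite darts for the other. The remaining triples are exactly those listed in (ii), which proves (ii).

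Part (iii) follows from Petersen's 2-factorisation theorem. ∎

### 2.3 Constraint satisfaction

For a finite relational structure $\mathbf T$, the problem $\mathrm{CSP}(\mathbf T)$ asks whether a conjunction of constraints from $\mathbf T$ is satisfiable. A *pp-definition* uses relations of $\mathbf T$, equality, conjunction and existential quantifiers. A *core* is a structure all of whose endomorphisms are automorphisms. A *Siggers polymorphism* is a four-ary operation $s$ that preserves all relations and satisfies $s(a,r,e,a)=s(r,a,r,e)$ identically.

Let $R_{1/3}=\{100,010,001\}$. Its CSP, positive 1-in-3-SAT, is NP-complete [21]. We use three further published facts.

**(F1)** If $\mathbf T$ has a Siggers polymorphism, then $\mathrm{CSP}(\mathbf T)$ is in P [8, 22].

**(F2)** A finite core $\mathbf T$ has no Siggers polymorphism if and only if, for some subset $C$ of its domain and some surjection $\chi:C\to\{0,1\}$, the relation $\chi^{-1}(R_{1/3})\subseteq C^3$ is pp-definable in $\mathbf T$ with constants. This holds in particular if disequality on a three-element subset is pp-definable with constants. See [9, 10, 2, 14].

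**(F3)** $F(s,c)$-Cover is NP-complete on simple inputs when $s\ge2$ and $s+c\ge3$ [3].

### 2.4 The criterion

Let $H$ be connected, with minimum degree at least three. Call $H$ *tame* if, for every type $t$ with $k_t\ge3$ and every vertex $u$, all darts of $D_t(u)$ have the same head and at most one of them is a semi-edge.

Define the following relations on $V(H)$.

- For each type $t$, the relation $S_t$ consists of the tuples $(u,\operatorname{head}\alpha_1,\dots,\operatorname{head}\alpha_{k_t})$ in which $\alpha_1,\dots,\alpha_{k_t}$ is an ordering of $D_t(u)$.
- For each symmetric $t$ with $k_t=2$, the set $O_t$ consists of the vertices on odd cycles of $H_t$, including loops.
- For each symmetric $t$ with $k_t=2$, the set $Z_t$ consists of the vertices that have a semi-edge of type $t$.

The structure $\mathbf S(H)$ has the relations $S_t$ and $O_t$. The structure $\mathbf S^+(H)$ also has the relations $Z_t$.

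**Theorem 6.** *Let $H$ be connected with minimum degree at least three, and let $g\ge3$.*

*(a) If $H$ is not tame, or $\mathbf S(H)$ has no Siggers polymorphism, then $H$-Cover is NP-complete on connected simple inputs of girth at least $g$.*

*(b) If $\mathbf S^+(H)$ has no Siggers polymorphism, then $H$-Cover is NP-complete on connected inputs.*

*(c) Let $H$ be tame. If $\mathrm{CSP}(\mathbf S(H))$ is in P, then $H$-Cover is in P on ordinary inputs. If $\mathrm{CSP}(\mathbf S^+(H))$ is in P, then $H$-Cover is in P on all inputs.*

## 3. The extension lemma

A *partial graph* is a typed graph in which some darts are *free*, meaning that they have no opposite. Every vertex still has its full set of darts. A *partial covering* is defined like a covering, with no condition on the opposites of free darts.

*Cutting* an edge makes its two darts free. *Joining* two free darts of reverse types makes them into an edge. The partial graph $G-x$ is obtained by deleting $x$ and $D(x)$, so that the opposites of the deleted darts become free.

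The first lemma is a linear version of M. Hall's argument for free groups [13]. Results of this kind are known (compare [20]), and we include the short proof.

**Lemma 7.** *Let $\mathbb F$ be a finite field, $\Gamma$ a finitely generated free group, and $Q$ a finitely presented $\mathbb F\Gamma$-module. For every finite set $E\subseteq Q\setminus\{0\}$ there is a homomorphism $\theta$ from $Q$ to a finite $\mathbb F\Gamma$-module with $0\notin\theta(E)$.*

*Proof.* Fix a finite presentation with generators $q_j$. Choose $r$ so that the relations, and expressions for the elements of $E$, involve only words of length at most $r$. Let $Q_0\subseteq Q$ be the finite vector space spanned by the elements $wq_j$ with $|w|\le r$.

Each free generator $\gamma$ restricts to a linear isomorphism $Q_0\cap\gamma^{-1}Q_0\to\gamma Q_0\cap Q_0$. Extend it to a linear automorphism $\rho(\gamma)$ of $Q_0$. Since $\Gamma$ is free, this defines a representation $\rho$.

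Induction on the length of a reduced word gives $\rho(w)q_j=wq_j$ for $|w|\le r$. So the defining relations of $Q$ hold in the module $(Q_0,\rho)$. Hence $q_j\mapsto q_j$ defines a homomorphism $\theta:Q\to(Q_0,\rho)$. It is the identity on $Q_0$, which contains $E$. ∎

**Lemma 8 (extension lemma).** *Let $G_0$ and $H$ be typed graphs with the same types. Suppose that $G_0$ is connected, ordinary, and of minimum degree at least two. Let $x_0\in V(G_0)$, $g\ge3$ and $q\ge1$.*

*There is a finite connected cover $G$ of $G_0$, with a vertex $x$ above $x_0$, such that:*

*(i) $G$ is simple, has girth at least $g$, and has order divisible by $q$.*

*(ii) For every partial covering $\varphi:G-x\to H$, the darts $\varphi(\bar d)$ with $d\in D(x)$ all have the same head $u$. Extending the vertex map of $\varphi$ by $x\mapsto u$ gives an obedient map on $G$.*

*(iii) $G-x$ is connected.*

*Proof.* **Linearisation.** Let $p$ be a prime larger than all degrees, and put $\mathbb F=\mathbb F_p$. Let $U$ be the $\mathbb F$-vector space with basis $\{[u]:u\in V(H)\}$. Define linear maps $\mu_t:U\to U$ by

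$$\mu_t[u]=\sum_{\alpha\in D_t(u)}[\operatorname{head}\alpha].$$

For a possibly infinite typed graph $K$, let $C^0(K)$ be the space of finitely supported functions $V(K)\to U$. Let $C^1(K)$ be the space of finitely supported $U$-valued functions on the pairs $(z,t)$, where $t$ is a type at the block of $z$. Define $\partial:C^0(K)\to C^1(K)$ by

$$(\partial h)(z,t)=\sum_{d\in D_t(z)}h(\operatorname{head}d)-\mu_th(z).$$

By the choice of $p$, a block-preserving map $f$ on a finite graph is obedient exactly when $\partial$ annihilates the function $z\mapsto[f(z)]$.

A covering $\pi$ between connected graphs induces surjections $\pi_*$ on $C^0$ and $C^1$, given by summation over fibres. These commute with $\partial$, because the lifts of a dart match the fibre of its tail bijectively with the fibre of its head.

**Choice of $G$.** Let $T$ be the universal covering tree of $G_0$. Choose $\tilde x\in V(T)$ above $x_0$, and let $\Omega$ be its closed neighbourhood. The deck group $\Gamma$ is free of finite positive rank, and it acts freely on $V(T)$ with finitely many orbits. Thus $C^0(T)$ and $C^1(T)$ are finitely generated free $\mathbb F\Gamma$-modules. The map $\partial$ is $\Gamma$-equivariant, so

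$$Q=C^1(T)/\partial C^0(T)$$

is finitely presented.

Only finitely many elements of $C^1(T)$ are supported on $\Omega$. Let $E$ be the set of their nonzero classes in $Q$, and take $\theta:Q\to Q_0$ from Lemma 7. Choose a normal subgroup $N$ of finite index in $\Gamma$ such that:

- $N$ acts trivially on $Q_0$;
- $N$ lies in the kernel of a surjection $\Gamma\to\mathbb Z/q$;
- no nonidentity element of $N$ moves a vertex by distance less than $g$.

The last condition excludes only finitely many conjugacy classes, so it can be met because free groups are residually finite.

Put $G=T/N$, with projection $\pi:T\to G$, and put $x=\pi(\tilde x)$. Then (i) holds, and $\pi$ is injective on $\Omega$.

**Claim.** *If $h\in C^0(G)$ and $\partial h$ is supported on $\pi(\Omega)$, then $h$ can be changed at $x$ alone so that $\partial h=0$.*

Write $\partial h=\pi_*c$ with $c$ supported on $\Omega$. The composite $\Theta:C^1(T)\to Q\to Q_0$ is $N$-invariant. The kernel of $\pi_*$ is spanned by the elements $\gamma c'-c'$ with $\gamma\in N$, so $\Theta$ factors through $\pi_*$.

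Choose $\tilde h\in C^0(T)$ with $\pi_*\tilde h=h$. Then $\pi_*c=\pi_*\partial\tilde h$, and therefore $\Theta(c)=\Theta(\partial\tilde h)=0$. By the choice of $\theta$, the class of $c$ in $Q$ is zero. Thus $c=\partial h'$ for some finitely supported $h'$ on $T$.

Suppose that the support of $h'$ contains a vertex other than $\tilde x$, and let $z$ be such a vertex farthest from $\tilde x$. Since $z$ has degree at least two, it has a neighbour $w$ still farther from $\tilde x$. The function $h'$ vanishes at $w$ and at every neighbour of $w$ other than $z$. If $t$ is the type of the dart from $w$ to $z$, then $c(w,t)=h'(z)\ne0$. But $w\notin\Omega$, a contradiction.

So $h'$ is supported on $\{\tilde x\}$, and $\partial(h-\pi_*h')=0$. This proves the claim.

**Proof of (ii).** Given $\varphi$, set $h(x)=0$, and set $h(z)=[\varphi(z)]$ for $z\ne x$. Then $\partial h$ is supported on $\pi(\Omega)$. For $d\in D_t(x)$ with head $y$, local bijectivity at $y$ gives

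$$(\partial h)(y,\bar t)=-[\operatorname{head}\varphi(\bar d)].$$

By the claim, some new value $h(x)=\xi$ makes $\partial h$ vanish. Hence $\xi=[\operatorname{head}\varphi(\bar d)]$ for every $d\in D(x)$. These heads are therefore a single vertex $u$, which lies in the block of $x$. The equation $\partial h=0$ now says that the extended map is obedient.

**Proof of (iii).** Carry out the construction with the target $H\sqcup G_0\sqcup G_0$ in place of $H$. This still gives (ii) for $H$. Every component of $G-x$ contains a neighbour of $x$. If there were two or more components, we could project one to the first copy of $G_0$ and the others to the second, contradicting (ii). ∎

We also need graphs $G_0$ with many coverings to $H$. For each block $A$, fix an index set $I_A$ with $k_t$ indices of each type $t$ at $A$. A *chart at $A$ with centre* $u\in A$ is a type-preserving bijection $\lambda:I_A\to D(u)$.

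The next lemma extends the multicovers of [16, 5], using a count in the style of Leighton [19].

**Lemma 9.** *For each block $A_0$ of $H$ there is a connected ordinary typed graph $G_0$ with a vertex $x_0$, whose darts are indexed by $I_{A_0}$, such that every chart at $A_0$ extends to a covering $G_0\to H$.*

*Proof.* Let $\Lambda_A$ be the set of charts at $A$, and put $n=|\Lambda_{A_0}|$. Let $\Delta_t$ be the set of all darts of $H$ of type $t$. For $t$ at $A$ we have $|\Delta_t|=|A|k_t=|\Delta_{\bar t}|$. Take a positive integer $L$ for which all the counts below are even integers.

For each block $A$ and each tuple $(\lambda_1,\dots,\lambda_n)\in\Lambda_A^n$, create $L|A|/|\Lambda_A|^n$ vertices. Give each of them darts indexed by $I_A$, and label dart $i$ by $(\lambda_1(i),\dots,\lambda_n(i))$.

For a fixed index $i$ of type $t$, the value $\lambda(i)$ is uniformly distributed on $\Delta_t$ as $\lambda$ ranges over $\Lambda_A$. So each label in $\Delta_t^n$ occurs $L|\Delta_t|^{1-n}$ times. This number is even and is the same for $t$ and $\bar t$. We can therefore pair all darts, without fixed points, so that paired darts have coordinatewise opposite labels.

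Each of the $n$ coordinates now defines a covering to $H$. Choose a vertex $x_0$ whose tuple lists all of $\Lambda_{A_0}$, and let $G_0$ be its component. ∎

## 4. Wires and simple inputs

In this section $H$ is connected and has minimum degree at least two.

Take $G$ and $x$ from Lemma 8, with $q=2|V(H)|$ and any choice of $G_0$. Cut an edge $\{a,\bar a\}$ with $a\in D_t(x)$. We call the result a *wire* of type $t$. It is connected by Lemma 8(iii).

**Lemma 10.** *In every partial covering $\varphi$ of a wire, the arcs of $\varphi(a)$ and $\varphi(\bar a)$ are reverses of each other. For every semi-edge $\sigma$ of $H$, we have $\varphi(a)=\sigma$ if and only if $\varphi(\bar a)=\sigma$.*

*Proof.* Apply Lemma 8(ii) to the restriction of $\varphi$ to $G-x$. Since $x$ has an uncut edge, the resulting vertex $u$ is $\varphi(x)$. Thus $\varphi(\bar a)$ has head $\varphi(x)$, and the vertex map of $\varphi$ is obedient on the uncut graph $G$.

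Now compare the multisets of heads at $x$ and cancel the uncut darts. This shows that the head of $\varphi(a)$ is the image of the tail of $\bar a$, which proves the first assertion.

By Lemma 5(i), every fibre has the even size $|V(G)|/|V(H)|$. So an even number of darts map to $\sigma$. Those that are not free come in opposite pairs. Hence both or neither of the two free darts map to $\sigma$. ∎

Given an ordinary typed graph $K$, form $K^\sharp$ as follows. Cut each edge $\{d,\bar d\}$, take a new wire of the type of $d$, and join $d$ to $\bar a$ and $\bar d$ to $a$.

**Lemma 11.** *The graph $K^\sharp$ is simple and has girth at least $g$. It is connected if $K$ is. If $K^\sharp\to H$, then $K\to H$.*

*Proof.* A cycle either lies inside a wire or traverses one, and a traversal uses at least $g-1$ edges inside the wire. This gives simplicity and the girth bound. Connectivity follows because wires are connected.

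Restrict a covering of $K^\sharp$ to the vertices and darts of $K$. By the first assertion of Lemma 10, the vertex map is obedient on $K$. By the second, the darts mapped to any given semi-edge form a perfect matching of the corresponding fibre in $K$. Different semi-edges give disjoint matchings. Lemma 5(ii) and (iii) now give $K\to H$. ∎

**Corollary 12.** *$H$-Cover on ordinary inputs reduces in polynomial time to $H$-Cover on simple inputs of girth at least $g$. The reduction preserves connectivity.*

*Proof.* Fix one wire for each type, built from the graph $G_0$ of Lemma 9. For every dart $\alpha$ of $H$ of that type, the wire has a partial covering with $a\mapsto\alpha$ and $\bar a\mapsto\bar\alpha$. So every covering of $K$ extends to $K^\sharp$. Lemma 11 gives the converse. ∎

**Proof of Theorem 4.** If $A$ is simple, there is nothing to prove. Otherwise $A$ contains a cycle. By residual finiteness of its fundamental group, $A$ has a finite connected simple cover $C$. By hypothesis $C\to B$.

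Prune $A$, $B$ and $C$ in parallel until $A$ has minimum degree at least two. Call the results $A'$, $B'$ and $C'$. Then $C'$ covers both $A'$ and $B'$. Coverings preserve degrees and refined colours, so $B'$ has minimum degree at least two and $A'$ is a typed graph for the types of $H=B'$.

For each edge of $A'$, build a wire by applying Lemma 8 with $G_0=A'$ and cutting a lift of that edge. With these wires, $(A')^\sharp$ is a simple cover of $A'$. Restoring the pendant trees gives a simple cover of $A$, which covers $B$ by hypothesis. Hence $(A')^\sharp\to B'$. Lemma 11 gives $A'\to B'$, and so $A\to B$. ∎

## 5. Simulating equality

In Sections 5 and 6, $H$ is connected and has minimum degree at least three.

A *star* at a block $A$ is a single vertex with free darts indexed by $I_A$. Its partial coverings are exactly the charts at $A$.

An *antistar* at $A$ is the partial graph $G-x$ obtained by applying Lemma 8 to the pair $G_0,x_0$ of Lemma 9. It is connected and ordinary. For each $i\in I_A$ it has a free dart $i^*$, whose type is the reverse of the type of $i$. Lemmas 9 and 8 give the following properties.

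**(A1)** For every chart $\lambda$ there is a partial covering with $i^*\mapsto\overline{\lambda(i)}$ for all $i$.

**(A2)** For every partial covering $\varphi$ there is a chart $\lambda$ such that $\varphi(i^*)$ and $\overline{\lambda(i)}$ have the same arc, for all $i$.

**Lemma 13 (completion).** *From a partial graph $P$ one can construct in polynomial time a graph $\widehat P$ that covers $H$ if and only if $P$ has a partial covering. If $P$ is ordinary, so is $\widehat P$. If $P$ is connected, so is $\widehat P$.*

*Proof.* Index the darts at each vertex of $P$, and add an antistar for that vertex. Each dart $d$ of $P$ now has a mirror dart $d^*$. Close the free darts as follows:

- for each edge $\{d,\bar d\}$ of $P$, join $d^*$ to $(\bar d)^*$;
- for each semi-edge $d$, make $d^*$ a semi-edge;
- for each free dart $d$, join $d$ to $d^*$.

Keep only the components that meet $P$. By (A1), every partial covering $\varphi$ of $P$ extends to a covering with $d^*\mapsto\overline{\varphi(d)}$. The converse follows by restriction. ∎

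**Lemma 14 (copier).** *For every type $t$ there is a connected ordinary partial graph with exactly four free darts, $e_1,e_2$ of type $t$ and $e_3,e_4$ of type $\bar t$, such that:*

*(i) for every dart $\alpha$ of $H$ of type $t$, some partial covering maps them to $\alpha,\alpha,\bar\alpha,\bar\alpha$;*

*(ii) in every partial covering, the arcs of their images are $(u,v),(u,v),(v,u),(v,u)$ for some $u,v$.*

*Proof.* Let $t$ be a type at $A$. Choose distinct indices $1,2,3\in I_A$, with $1$ of type $t$. Take stars $X_1,X_2$ and antistars $Y_1,Y_2$ at $A$. For $j=1,2$, make the following joins:

- dart $2$ of $X_j$ to dart $2^*$ of $Y_{3-j}$;
- dart $i$ of $X_j$ to dart $i^*$ of $Y_j$, for each $i\notin\{1,2\}$.

Call the result $P_t$. It has two free star darts and two free antistar darts.

A partial covering gives a chart for each of the four pieces, using (A2) for the antistars. If two pieces are joined at index $i$, their charts have the same arc at $i$. The joins at indices $2$ and $3$ connect all four pieces, so all four charts have the same centre $u$.

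On the indices of type $t$, the two star charts together list the arcs of $D_t(u)$ twice. So do the two antistar charts. Cancelling the joined indices gives the following statement.

> $(*)$ The images of the two free star darts have the same tail. Their arcs, as a multiset, are the reverses of the arcs of the images of the two free antistar darts.

Now join the two free star darts of $P_t$ to the two free star darts of a separate copy of $P_{\bar t}$. Orient the two new edges away from $P_t$. Their images have a common tail $u$, by $(*)$ for $P_t$. They have a common head $v$, by $(*)$ for $P_{\bar t}$. So both have arc $(u,v)$.

By $(*)$ again, both free darts left in $P_t$ receive the arc $(v,u)$, and both free darts left in $P_{\bar t}$ receive the arc $(u,v)$. This proves (ii).

For (i), use one chart with $\lambda(1)=\alpha$ on all four pieces of $P_t$, and one chart with $\lambda'(1)=\bar\alpha$ on all four pieces of $P_{\bar t}$. Then apply (A1). ∎

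**Lemma 15 (comparator).** *Let $t,t'$ be types at the same block. There is a connected ordinary partial graph with distinguished free darts $e,e'$, of types $\bar t,\bar{t'}$, with the following property. For darts $\alpha,\alpha'$ of $H$ of types $t,t'$, a partial covering with $e\mapsto\bar\alpha$ and $e'\mapsto\bar{\alpha'}$ exists if and only if $\alpha$ and $\alpha'$ have the same tail.*

*Proof.* If $t\ne t'$, a single antistar works, by (A1) and (A2).

Let $t=t'$. Choose distinct indices $1,2,3$, of types $t_1=t$, $t_2$ and $t_3$. Take a star $X$ and antistars $Y,Y'$. Join dart $2$ of $X$ to $2^*$ of $Y$, and dart $3$ of $X$ to $3^*$ of $Y'$. Let $e,e'$ be the darts $1^*$ of $Y,Y'$. By (A2), all three pieces have the same centre in every partial covering. This proves necessity.

Conversely, let $\alpha,\alpha'\in D_t(u)$. Choose

$$\beta\in D_{t_2}(u)\setminus\{\alpha\},\qquad \beta'\in D_{t_3}(u)\setminus\{\alpha',\beta\}.$$

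This is possible because $u$ has at least as many darts of each type as that type has occurrences in the list $t_1,t_2,t_3$. The following assignments are injective and preserve types, so they extend to charts:

- $1\mapsto\alpha$ and $2\mapsto\beta$ on $Y$;
- $2\mapsto\beta$ and $3\mapsto\beta'$ on $X$;
- $1\mapsto\alpha'$ and $3\mapsto\beta'$ on $Y'$.

Now apply (A1). ∎

Each free dart $d$ of a partial graph has two *terminals*. Under a partial covering $\varphi$, their values are the tail and the head of $\varphi(d)$.

A *linked instance* is a partial graph together with a list of equations between terminals. A solution is a partial covering that satisfies the equations. The instance is *connected* if its components are connected to one another through equations.

**Proposition 16.** *Solvability of linked instances reduces in polynomial time to $H$-Cover. Ordinary instances give ordinary graphs, and connected instances give connected graphs.*

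*Proof.* The block of a terminal is determined by the type of its dart. An equation between different blocks makes the instance unsolvable, so assume that there is none.

Join a free dart $d$ of type $t$ to the dart $e_3$ of a copier. This leaves two copies $e_1,e_2$ of $d$ and one reversed copy $e_4$. A chain of copiers provides any required number of copies and reversed copies.

In every partial covering, the copies receive the arc of $\varphi(d)$ and the reversed copies receive its reverse. Conversely, every value of $\varphi(d)$ extends over the chain.

Represent each occurrence of a tail terminal by its own copy, and each occurrence of a head terminal by its own reversed copy. Every equation now compares the tails of two free darts that occur in no other equation. Enforce it by joining these darts to a comparator. Finally, apply Lemma 13. ∎

## 6. Proof of Theorem 6

### 6.1 The algorithms

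Let $H$ be tame and let $G$ be a typed input. Introduce a variable for each vertex of $G$. For each vertex $x$ and each type $t$ at its block, impose $S_t$ on $x$ and the heads of the darts in $D_t(x)$. The solutions are exactly the obedient maps. It remains to enforce the condition of Lemma 5(ii) for each symmetric type $t$.

That condition is automatic when $H_t[v]$ has degree zero or one. In particular, nothing is needed when $k_t=1$.

**The case $k_t\ge3$.** Write $k_t=\varepsilon+2c$ with $\varepsilon\in\{0,1\}$. By tameness, each component of $H_t$ is either $F(\varepsilon,c)$ or two vertices joined by $k_t$ parallel edges. Both cover $F(\varepsilon,c)$. So we may reject unless $G_t\to F(\varepsilon,c)$.

By Petersen's theorem, this can be tested in polynomial time:

- for $\varepsilon=0$, it holds exactly when $G_t$ is ordinary;
- for $\varepsilon=1$, it holds exactly when no vertex of $G_t$ has two semi-edges and the vertices with none induce a graph with a perfect matching.

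If the test succeeds, the condition for $t$ holds for every obedient map. Indeed, when $H_t[v]$ has positive degree it equals $F(\varepsilon,c)$, and the fibre over $v$ is a union of components of $G_t$.

**The case $k_t=2$.** The components of $G_t$ and $H_t$ are cycles, or paths with a semi-edge at each end. Such a component covers $F(2,0)$ exactly when it is not an odd cycle.

Impose $O_t$ on each vertex that lies on an odd cycle of $G_t$. Impose $Z_t$ on each vertex that has a semi-edge of type $t$. Every covering satisfies these constraints, because an odd cycle can cover only an odd cycle and a semi-edge must map to a semi-edge.

These constraints are also sufficient.

- If $H_t[v]=F(0,1)$, then $v\notin Z_t$. The fibre over $v$ consists of cycles, so it covers $F(0,1)$.
- If $H_t[v]=F(2,0)$, then $v\notin O_t$. The fibre over $v$ has no odd cycle, so it covers $F(2,0)$.

In polynomial time we have either rejected $G$ or produced an equivalent instance of $\mathrm{CSP}(\mathbf S^+(H))$. If $G$ is ordinary, the instance uses no relation $Z_t$. This proves (c).

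### 6.2 Hardness from the CSP

Each relation of $\mathbf S^+(H)$ is exactly the set of value tuples of suitable terminals in a fixed connected partial graph.

- For $S_t$, use a star. The terminals are the tail of one dart and the heads of the darts of type $t$.
- For $O_t$, use a cycle of type $t$ whose length is odd and divisible by the lengths of all odd cycles of $H_t$. Leave all other darts free, and use the tail of one of them. Such a dart exists because $k_t=2$ and all degrees are at least three.
- For $Z_t$, use a star in which one dart of type $t$ is made a semi-edge. The terminal is the tail of another dart.

Given a CSP instance, take one such partial graph for each constraint, and equate the terminals that represent the same variable. This gives an equivalent linked instance. It is connected if the CSP instance is, and it is ordinary if no $Z_t$ occurs.

Let $\mathbf T$ be $\mathbf S(H)$ or $\mathbf S^+(H)$. An endomorphism of $\mathbf T$ is an obedient map from $H$ to itself, so it is bijective by Lemma 5(i). Hence $\mathbf T$ is a core.

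The *canonical instance* of $\mathbf T$ has a variable $z_u$ for each $u\in V(H)$ and a constraint for each tuple of each relation. It is connected, and its solutions are the automorphisms of $\mathbf T$.

Suppose that $\mathbf T$ has no Siggers polymorphism. We check that $\mathrm{CSP}(\mathbf T)$ is NP-hard on connected instances.

Positive 1-in-3-SAT is NP-hard on connected instances. Indeed, any two variables $x,y$ can be connected, without restricting their values, by clauses $(x,a,b),(b,c,d),(d,e,y)$ in which $a,b,c,d,e$ are new variables.

Given a connected instance, replace each clause by the pp-definition from (F2). Represent the constants by the variables $z_u$ of one shared canonical instance. Any solution can be composed with an automorphism so that $z_u=u$ for all $u$. So the reduction is correct.

The three variables of a clause remain in one component, because $R_{1/3}$ is not a Cartesian product of relations of smaller arity. Hence all original variables lie in one component. Every other component is satisfiable, because the defined relation is nonempty, and so it can be discarded.

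Proposition 16 now proves (b). Together with Corollary 12, it also proves (a) when $\mathbf S(H)$ has no Siggers polymorphism.

### 6.3 Targets that are not tame

Suppose first that $k_t\ge3$ and that two darts of some $D_t(u)$ have different heads. In $S_t$, fix the first coordinate to $u$. Fix all but three of the other coordinates so that the three remaining heads are not all equal.

If the remaining multiset is $\{a,a,b\}$, we obtain $R_{1/3}$ on $\{a,b\}$. If it has three distinct elements, projection to two coordinates gives disequality on those elements. By (F2), $\mathbf S(H)$ has no Siggers polymorphism, and Section 6.2 applies.

Otherwise, for every type $t$ with $k_t\ge3$, the darts of each $D_t(u)$ have a common head. Since $H$ is not tame, for one such type $t$ some vertex has two semi-edges. Put

$$L=\{u:(u,\dots,u)\in S_t\}.$$

Choose $v\in L$ with the largest number $s$ of semi-edges of type $t$. Then $H_t[v]=F(s,c)$ with $s\ge2$ and $s+c\ge3$.

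We reduce from $F(s,c)$-Cover, using (F3). Let $K$ be a simple $k_t$-regular graph, and give all its darts type $t$. By Proposition 16 and Corollary 12, it suffices to build a connected ordinary linked instance that is solvable exactly when $K\to F(s,c)$.

**Case 1: there is another type at the block of $v$.** Start with the linked instance representing the canonical instance of $\mathbf S(H)$. For each $u\in L$, add a copy of $K$ in which all darts of other types are free. Using these free darts, equate every vertex of the copy with $z_u$.

If $K\to F(s,c)$, then $K$ covers $H_t[u]$ for every $u\in L$, by Lemma 5(iii) and the maximality of $s$. So there is a solution with $z_u=u$ for all $u$.

Conversely, a solution induces an automorphism of $\mathbf S(H)$, which permutes $L$. Some copy of $K$ is therefore mapped entirely to $v$, and so $K\to F(s,c)$.

**Case 2: there is no other type at that block.** Then $H=F(s,c)$, and we only need to make the input connected. We may assume that all components $K_1,\dots,K_m$ of $K$ have even order, since otherwise $K$ has no perfect matching.

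Cut one edge $\{d_i,\bar d_i\}$ in each $K_i$. For $i<m$, connect $\bar d_i$ to $d_{i+1}$ by a path through two new stars.

Coverings of the $K_i$ extend over these paths, because at most two of the $k_t\ge3$ possible images of each middle dart are forbidden.

Conversely, consider a partial covering and a semi-edge $\sigma$ of $H$. Since $K_i$ has even order, both or neither of $d_i,\bar d_i$ map to $\sigma$. So $K_i$ has $s$ disjoint perfect matchings, and it covers $F(s,c)$.

This completes the proof of Theorem 6. ∎

## 7. Proofs of Theorems 1–3

**Proof of Theorem 1.** For connected $H$, combine Section 2.1, Theorem 6 and (F1). Tameness can be checked directly, and the existence of a Siggers polymorphism is decided by a finite search.

Now let $H$ have components $H_1,\dots,H_r$. We use two results of [6], each valid for both surjective and equitable covers.

1. The problem can be solved in polynomial time once we know which components of the input cover which $H_i$.
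2. The problem is NP-complete on simple inputs if some $H_i$-Cover is NP-complete on connected simple inputs.

These give the dichotomy for simple inputs and the polynomial case for arbitrary inputs.

It remains to treat the case in which $H_1$-Cover is NP-complete on arbitrary connected inputs. Let $G$ be connected. We may assume that it has $n|V(H_1)|$ vertices for an integer $n$. For the surjective and equitable problems respectively, use the disjoint unions

$$G+H_2+\dots+H_r\qquad\text{and}\qquad G+nH_2+\dots+nH_r.$$

If $G\to H_1$, both are yes-instances.

Otherwise the set $J=\{j:G\to H_j\}$ omits $1$. By transitivity, $G$ and all copies of $H_j$ with $j\in J$ must map into $\bigcup_{j\in J}H_j$. In the first instance, this leaves only $r-|J|-1$ components to cover the other $r-|J|$ components of $H$. In the second, more than $n\sum_{j\in J}|V(H_j)|$ vertices map into that union, although an equitable cover must be $n$-fold. So both are no-instances. ∎

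**Proof of Theorem 2.** The graph $H$ has one block and one type, with $k_t=d$. It is tame exactly when it is one of the listed graphs. For those graphs, $\mathrm{CSP}(\mathbf S^+(H))$ is trivial or is graph 2-colouring. Apply Theorem 6. ∎

**Proof of Theorem 3.** An input with a semi-edge cannot cover an ordinary target. So the first assertion follows from Theorem 1(b). For disconnected targets it follows from the two results of [6] quoted above.

We now construct $H^*$. Its vertex set is $B\cup A_1\cup A_2\cup A_3$, where

$$B=\{000,011,101,110\}\subseteq\mathbb F_2^3,\qquad A_i=\{a_i^0,a_i^1\}.$$

Its edges and semi-edges are as follows.

- Each $b\in B$ is joined to $a_i^{b_i}$, for $i=1,2,3$.
- Each vertex of $A_i$ has $i$ loops.
- The vertex $000$ has one loop.
- Each of the other three vertices of $B$ has two semi-edges.

The graph is connected. The degrees on $B,A_1,A_2,A_3$ are $5,4,6,8$. This partition is stable under colour refinement, so its classes are the blocks. The only types with $k_t\ge3$ are those of the loops on $A_2$ and $A_3$. Hence $H^*$ is tame.

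Identify each $A_i$ with $\mathbb F_2$. Let $\kappa_i$ be the nonzero element of $B$ whose $i$-th coordinate is zero. The relations of $\mathbf S(H^*)$ are:

- all-equal relations on single blocks;
- the relations $\{(b,a)\in B\times A_i: b_i=a\}$;
- the relations $\{(a,b,b')\in A_i\times B^2: b_i=a,\ b+b'=\kappa_i\}$;
- the two sets $O_t$, which are $\{000\}$ and $A_1$.

Each constraint fixes the blocks of its variables. If these requirements are consistent, the instance is a system of linear equations over $\mathbb F_2$. So $\mathrm{CSP}(\mathbf S(H^*))$ is in P. By Theorem 6(c), $H^*$-Cover is in P on ordinary inputs, and in particular on simple inputs.

The structure $\mathbf S^+(H^*)$ also contains the relation $Z_t=\{011,101,110\}$. On $B$, the condition $b_3=0$ is equivalent to $b_1=b_2$, and the condition $b_2=0$ is equivalent to $b_1=b_3$. So the natural bijections $A_1\to A_2$ and $A_1\to A_3$ are pp-definable with constants.

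Combining these bijections with $Z_t$, we pp-define on $A_1$ the ternary relation "exactly one coordinate is zero". This is $R_{1/3}$ with the two values exchanged. By (F2), $\mathbf S^+(H^*)$ has no Siggers polymorphism. By Theorem 6(b), $H^*$-Cover is NP-complete. ∎
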